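\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Mythm}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Ex}{Example}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Homogeneous spheres]{On the quasisymmetric uniformization of homogeneous spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasisymmetric maps, Bi-Lipschitz homogeneity, Discrete modulus}
\subjclass[2020]{Primary 30L10, Secondary 30C65.}

\begin{abstract}
Theorems of Erkama and Bishop recognize quasicircles by their homogeneity. We study the same problem for $2$-spheres. We show that a bi-Lipschitz homogeneous metric $2$-sphere is quasisymmetric to the round one if it is doubling and of bounded turning, whatever its Hausdorff dimension. These two conditions are automatic for geodesic spheres and for ambiently homogeneous spheres in $\mathbb R^3$. We also characterize quasisymmetric spheres by a homogeneity property. The corresponding statement for tori is false.
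\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a metric $2$-sphere, that is, a metric space homeomorphic to the round sphere $\mathbb S^2$. We call $X$ a \emph{quasisymmetric sphere} if there is a quasisymmetric homeomorphism of $X$ onto $\mathbb S^2$. The quasisymmetric uniformization problem asks how to recognize such spaces (see \cite{Bonk}, and \S2 for the terminology). A metric circle is a quasisymmetric circle exactly when it is doubling and of bounded turning \cite{TV}. In dimension two these conditions are necessary but not sufficient.

In the plane, quasicircles can also be recognized by homogeneity, an approach going back to Gehring and Palka \cite{GP}. Erkama \cite{Erkama} proved that a Jordan curve is a quasicircle if quasiconformal maps of the plane preserving it act transitively on it. Bishop \cite{Bishop} reached the same conclusion for planar Jordan curves which are homogeneous under their own bi-Lipschitz homeomorphisms.

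We consider whether bi-Lipschitz homogeneity is enough to uniformize a $2$-sphere. To our knowledge this has remained open, even for geodesic spheres. Bonk and Kleiner obtained parametrizations of linearly locally connected spheres which are Ahlfors $2$-regular or Ahlfors regular and Loewner \cite{BK}, and of Ahlfors regular spheres of minimal dimension with a suitable quasi-M\"obius group action \cite{BK2}. Freeman \cite{Freeman} treated spaces having inversions and a transitive uniformly bi-Lipschitz group. Le Donne \cite{LD} showed that bi-Lipschitz homogeneous geodesic surfaces are locally doubling. Our main result assumes nothing about dimension, and no maps which change the scale.

\begin{Mythm}\label{T1}
Let $X$ be a doubling metric $2$-sphere of bounded turning. Suppose that for any $x,y\in X$ some bi-Lipschitz homeomorphism of $X$ sends $x$ to $y$. Then $X$ is a quasisymmetric sphere.
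\end{Mythm}

Theorem \ref{T1} fails for tori and for $3$-spheres (\S7), so it has no local proof. We show that if $X$ is not a quasisymmetric sphere, then at some small scale it carries a structure resembling a foliation. Homogeneity excludes singularities of this structure, and we get a fixed point free map of $X$ close to the identity, which is impossible.

A quasisymmetrically invariant form of the theorem gives a characterization. We say that a homeomorphism $f$ \emph{quasi-preserves} a measure $\mu$ if $C^{-1}\mu(A)\le\mu(f(A))\le C\mu(A)$ for some $C$ and all Borel sets $A$.

\begin{Mythm}\label{T2}
A metric $2$-sphere $X$ is a quasisymmetric sphere if and only if
\begin{enumerate}
\item $X$ is doubling and of bounded turning, and
\item for some Borel probability measure $\mu$, the quasisymmetric homeomorphisms of $X$ which quasi-preserve $\mu$ act transitively.
\end{enumerate}
\end{Mythm}

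In the ambient setting of Erkama's theorem, no metric hypothesis is needed.

\begin{Mythm}\label{T3}
Let $\Sigma\subset\mathbb R^3$ be homeomorphic to $\mathbb S^2$. Suppose that the bi-Lipschitz homeomorphisms of $\mathbb R^3$ preserving $\Sigma$ act transitively on $\Sigma$. Then $\Sigma$, with the Euclidean distance, is a quasisymmetric sphere.
\end{Mythm}

Combining Theorem \ref{T1} with Le Donne's result, we get the following.

\begin{Cor}\label{C1}
Every bi-Lipschitz homogeneous geodesic $2$-sphere is a quasisymmetric sphere.
\end{Cor}

We do not know whether the measure can be omitted from Theorem \ref{T2}. Also, Theorem \ref{T3} gives a parametrization of $\Sigma$; we do not claim that it extends to $\mathbb R^3$.

\section{Preliminaries}
\subsection{Metric spaces.}
We write $B(x,r)$ and $\overline B(x,r)$ for open and closed balls, and $\osc(u;A)=\sup_Au-\inf_Au$. A homeomorphism $f$ is \emph{($\eta$-)quasisymmetric} if
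\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)
\]
for a homeomorphism $\eta$ of $[0,\infty)$ and all distinct $x,y,z$. A space is \emph{doubling} if there are $C_0,Q\ge1$ such that an $r$-separated subset of a ball of radius $R\ge r$ has at most $C_0(R/r)^Q$ points.

We use two conditions involving a constant $\lambda\ge2$.
\begin{enumerate}
\item[(L1)] Any two points $x,y$ are joined by a path of diameter at most $\lambda d(x,y)$.
\item[(L2)] Any two points outside a ball $B(x,\lambda r)$ are joined by a path outside $B(x,r)$.
\end{enumerate}
A compact space has \emph{bounded turning} if it satisfies (L1). It is \emph{linearly locally connected} if it satisfies both conditions. The doubling and bounded turning properties are quasisymmetric invariants.

\subsection{Homogeneity.}
A space is \emph{bi-Lipschitz homogeneous} if its bi-Lipschitz homeomorphisms act transitively. The constants are then uniform, by the following standard argument (cf.\ \cite{MNP}).

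\begin{lemma}\label{Baire}
Let a group $G$ act transitively on a compact metric space $X$ by homeomorphisms. Suppose that $G$ is an increasing union of sets $G_n=G_n^{-1}$, that each $G_nG_n$ lies in some $G_{n'}$, and that the sets $G_nx$ are closed. Then $G_nx=X$ for some $n$ and all $x$.
\end{lemma}
\begin{proof}
Fix $o\in X$. By Baire's theorem some $G_no$ has an interior point. Finitely many translates of its interior cover $X$, so $G_mo=X$ for some $m$. Now use $G_mG_m$.
\end{proof}

Thus a compact bi-Lipschitz homogeneous space has a constant $L\ge2$ for which the family $\mathcal G$ of $L$-bi-Lipschitz homeomorphisms is transitive.

\begin{lemma}\label{LLC}
A compact bi-Lipschitz homogeneous space $X$ satisfying {\rm(L1)} also satisfies {\rm(L2)}, with a larger $\lambda$.
\end{lemma}
\begin{proof}
Let $M$ be large compared with $L$ and $\lambda$. Suppose that two points outside $B(x,Mr)$ cannot be joined outside $B(x,r)$. By (L1) there is a continuum $K$ with $B(x,r)\subset K\subset\overline B(x,\lambda r)$, and it separates the two points. Applying $\mathcal G$, we get for each $y$ a continuum $K_y\subset\overline B(y,L\lambda r)$ containing $y$ such that $X\setminus K_y$ has at least two \emph{large} components. By this we mean components which meet $X\setminus B(y,Mr/L)$.

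Fix a finite $r$-dense set $S$. Choose $y$ and a large component $D$ of $X\setminus K_y$ with $\#(S\cap D)$ minimal. By (L1) there is $z\in S\cap D$ with $d(y,z)\ge Mr/L-r$. Then $K_z$ misses $K_y$, so $K_z\subset D$. The set $X\setminus D$ is connected, so it lies in one component of $X\setminus K_z$. Hence some large component of $X\setminus K_z$ is contained in $D\setminus\{z\}$. This contradicts minimality.
\end{proof}

\subsection{Discrete modulus.}
Let $X$ be a doubling, linearly locally connected metric $2$-sphere. For $\delta>0$ choose a maximal $\delta$-separated set $V=V_\delta$, and put $U_v=B(v,2\delta)$. Declare $v\ne v'$ adjacent, $v\sim v'$, if $U_v\cap U_{v'}\neq\emptyset$. This graph is connected and its valence is bounded independently of $\delta$.

A \emph{chain} is a path in the graph. By (L1), every chain is \emph{traced} by a path in $X$ which passes through its vertices and stays within $4\lambda\delta$ of them. Conversely, the vertices $v$ for which $U_v$ meets a given path form a connected set.

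A chain \emph{joins} $A\subset X$ to $B\subset X$ if $U_v$ meets $A$ for its first vertex and meets $B$ for its last. A weight $w:V\to[0,\infty)$ is \emph{admissible} for $(A,B)$ if its sum over the vertices of each such chain is at least $1$. Let $\operatorname{mod}_\delta(A,B)$ be the minimum of $\|w\|^2=\sum w(v)^2$ over admissible weights (cf.\ \cite{Cannon}). We use the following criterion of Bonk and Kleiner.

\begin{Pro}[\cite{BK}, Theorem 10.4]\label{BKcrit}
Let $X$ be as above and let $\Lambda>1$. If $\operatorname{mod}_\delta(B(x,a),X\setminus B(x,\Lambda a))$ is bounded over all $x\in X$ and $a\ge\delta>0$, then $X$ is a quasisymmetric sphere.
\end{Pro}

\subsection{Topology of the sphere.}
In this subsection $X$ is a linearly locally connected metric $2$-sphere.

\begin{lemma}\label{curve}
If $X\ne B(y,2\lambda s)$, then there is a Jordan curve in $\{s<d(y,\cdot)<2s\}$ which separates $B(y,s/\lambda)$ from $X\setminus B(y,2\lambda s)$.
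\end{lemma}
\begin{proof}
Take $q\notin B(y,2\lambda s)$. By the plane separation theorem (\cite{Whyburn}, VI.3), some Jordan curve missing the disjoint compact sets $\overline B(y,s)$ and $X\setminus B(y,2s)$ separates $y$ from $q$. Now apply (L1) and (L2).
\end{proof}

The Euler characteristic enters only through the next lemma.

\begin{lemma}\label{fixed}
Let $\mathcal G=\mathcal G^{-1}$ be a transitive family of homeomorphisms of $X$. If $\rho_0>0$ is small enough, then there are no numbers $0<\sigma<\rho\le\rho_0$ and sets
\[
P_0(x)\subset\dots\subset P_4(x)\subset F_0(x)\subset\dots\subset F_4(x)\qquad(x\in X)
\]
with the following properties.
\begin{enumerate}
\item[(i)] The sets $F_a(x)$ are open subsets of $B(x,\rho_0)$, and their components have diameter less than $\rho$. The set $X\setminus F_4(x)$ has a connected subset which contains $B(x,\sigma)$ and has diameter greater than $2\lambda\rho$.
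\item[(ii)] If $d(x,x')<\sigma$ and $a\le3$, then $P_a(x)\subset P_{a+1}(x')$ and $F_a(x)\subset F_{a+1}(x')$.
\item[(iii)] If $g\in\mathcal G$ and $a\le3$, then $g(P_a(x))\subset P_{a+1}(g(x))$ and $g(F_a(x))\subset F_{a+1}(g(x))$.
\item[(iv)] Let $k(x;a,b)$ be the number of components of $F_b(x)$ meeting $P_a(x)$. Then $0<k(o;0,4)=k(o;4,0)<\infty$ for some $o\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that they exist. The number $k(x;a,b)$ is nondecreasing in $a$ and nonincreasing in $b$. By (iii),
\[
k(o;a-1,b+1)\le k(x;a,b)\le k(o;a+1,b-1)\qquad(1\le a,b\le3).
\]
By (iv), all these numbers are equal.

Let $S(x)$ be the set of components of $F_1(x)$ meeting $P_1(x)$. Each $p\in P_3(x)$ therefore lies in a member $[p]_x$ of $S(x)$. Moreover, two points of $P_3(x)$ in the same component of $F_3(x)$ have the same class. If $d(x,x')<\sigma$, it follows from (ii) that
\[
\tau_{xx'}:S(x)\to S(x'),\qquad[p]_x\mapsto[p]_{x'}\quad(p\in P_2(x))
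\]
is well defined. Evaluating on $P_1(x)$, we see that $\tau_{x'x''}\tau_{xx'}=\tau_{xx''}$ for points at mutual distance less than $\sigma$. Also $\tau_{xx}$ is the identity.

Triangulate $X$ by triangles of diameter less than $\sigma$. Since $X$ is simply connected, we may choose $s(v)\in S(v)$ at the vertices so that $\tau_{vv'}s(v)=s(v')$ for every edge $vv'$. Choose $\Phi(v)\in P_1(v)\cap s(v)$. For an edge $vv'$, both $\Phi(v)$ and $\Phi(v')$ lie in $s(v)$. So we may extend $\Phi$ to the edge by a path in $F_1(v)$.

Let $\Delta$ be a triangle with a vertex $v$. By (ii), the loop $\gamma=\Phi(\partial\Delta)$ lies in $F_2(v)$. Hence it lies in $B(z,\rho)$, where $z=\Phi(v)$. By (L2), one component $W$ of $X\setminus\gamma$ contains $X\setminus B(z,\lambda\rho)$. The connected set in (i) misses $\gamma$ and is not contained in $B(z,\lambda\rho)$. So it lies in $W$, and $\Delta\subset W$.

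As $W$ is a simply connected domain, some closed Jordan disk $D\subset W$ contains both $\Delta$ and $X\setminus B(z,\lambda\rho)$. We extend $\Phi$ over $\Delta$ with values in the open disk $X\setminus D$.

The resulting map $\Phi:X\to X$ has no fixed point, and it moves points by at most $3\lambda\rho_0$. For small $\rho_0$ it is homotopic to the identity. This contradicts the Lefschetz fixed point theorem.
\end{proof}

\section{Proof of Theorem \ref{T1}}
By Lemma \ref{LLC}, $X$ is linearly locally connected. Assume that it is not a quasisymmetric sphere. The argument has seven steps. The first three do not use homogeneity, and they prove the following.

\begin{Pro}\label{null}
There are points $o_n$, numbers $r_n\to0$ and $\delta_n$ with $\delta_n/r_n\to0$, and continuous functions $u_n:X\to[0,1]$ with these properties.
\begin{enumerate}
\item[(a)] $u_n$ takes the values $0$ and $1$ in $B(o_n,10r_n)$.
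\item[(b)] For all $R,\varepsilon>0$ there is $\tau>0$ such that, for large $n$, we have $\osc(u_n;A)\le\varepsilon$ whenever $A\subset B(o_n,Rr_n)$ and $\diam A\le\tau r_n$.
\item[(c)] For all $R,H>0$,
\[
\sum_{v\in V_{\delta_n}\cap B(o_n,Rr_n)}\osc(u_n;B(v,H\delta_n))^2\to0.
\]
\end{enumerate}
\end{Pro}

Below, $c$ and $C$ denote positive constants depending only on $\lambda,C_0,Q$, unless other arguments are shown.

\medskip\noindent
{\bf Step 1: Defining weighted capacities.}
Fix $\delta$ and put $p=16Q$. For $\varphi:V\to\mathbb R$, $x\in X$ and $r\ge\delta$, set
\[
\theta_{x,r}(v)=\Big(1+\frac{d(x,v)}r\Big)^{-p},\qquad
\mathcal E(\varphi;x,r)=\sum_v\theta_{x,r}(v)\sum_{v'\sim v}(\varphi(v)-\varphi(v'))^2.
\]
A \emph{condenser} $(x,r,K_0,K_1)$ of scale $r$ consists of disjoint connected sets $K_0,K_1\subset V$, both of diameter at least $r$ and both meeting $B(x,10r)$. Its \emph{capacity} is the minimum of $\mathcal E(\varphi;x,r)$ over all $\varphi$ equal to $0$ on $K_0$ and to $1$ on $K_1$. By truncation, if $\varphi\le\alpha$ on $K_0$ and $\varphi\ge\beta>\alpha$ on $K_1$, then $\mathcal E(\varphi;x,r)$ is at least $(\beta-\alpha)^2$ times the capacity.

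\medskip\noindent
{\bf Step 2: Finding a condenser of small capacity.}
Put $\Lambda=100\lambda^2$. Let $M$ be the maximum of $\operatorname{mod}_\delta(B(x,a),X\setminus B(x,\Lambda a))$ over $x\in X$ and $a\ge\delta$, and fix $x,a$ attaining it. By Proposition \ref{BKcrit}, $M\to\infty$ along a sequence of values of $\delta$. We work along this sequence.

The doubling property gives $M\le C(a/\delta)^Q$. Hence the number
\[
t=aM^{-1/(8Q)}
\]
satisfies $t\to0$, $t/a\to0$ and $\delta/t\to0$. Let $m>0$ be the infimum of the capacities of all condensers of scale in $[\delta,t]$. We claim that
\begin{equation}\label{small}
m\le CM^{-3/4}.
\end{equation}

Call a chain joining $B(x,a)$ to $X\setminus B(x,\Lambda a)$ a \emph{crossing chain}, and let $w_0$ be the extremal weight. By the Lagrange multiplier rule, $w_0=\sum_\gamma\nu_\gamma1_\gamma$, where $\nu_\gamma\ge0$ and $\gamma$ runs over the vertex sets of crossing chains of $w_0$-sum $1$. Taking the inner product with $w_0$ gives $\sum\nu_\gamma=M$. Put
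\[
w(v)=M^{-1}\sum_{d(v,v')\le8\lambda\delta}w_0(v').
\]
Then $\|w\|^2\le C/M$, and
\begin{equation}\label{block}
\sum_{v\in\Gamma}w(v)\ge1\quad\text{if every crossing chain comes within $8\lambda\delta$ of $\Gamma\subset V$.}
\end{equation}

Fix $q\notin B(x,\Lambda a)$. By Lemma \ref{curve}, there is a Jordan curve $J$ in $\{10\lambda a<d(x,\cdot)<20\lambda a\}$ separating $x$ from $q$. For $y\in J$, the definition of $M$ gives an admissible weight $w_y$ for $(B(y,a/\Lambda),X\setminus B(y,a))$ with $\|w_y\|^2\le M$. We may assume that $w_y=0$ on $B(y,a/2\Lambda)$, since every joining chain has a joining subchain which avoids this ball.

Consider a condenser $(y,t,K_0,K_1)$ with $y\in J$ and $K_0\subset B(y,10t)$. The \emph{cost} of a chain is the sum of $w+w_y$ over its vertices other than the first. Let $\varphi(v)$ be the least cost of a chain from $K_0$ to $v$. Then $\varphi=0$ on $K_0$, and
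\[
\mathcal E(\varphi;y,t)\le C\big(M^{-1}+(t/a)^pM\big)\le C/M.
\]
Thus some chain from $K_0$ to $K_1$ has cost at most $\varepsilon:=C(Mm)^{-1/2}$. We may assume that $\varepsilon<1$, since otherwise \eqref{small} holds. The chain then stays in $B(y,a)$, by the admissibility of $w_y$. We call it a \emph{cheap chain}.

Let $S$ be a maximal $t$-separated subset of $J$, so that $\#S\le CM^{1/8}$. For $y\in S$, choose a condenser as above with $K_0\subset B(y,2t)$ and $K_1\cap B(y,5t)=\emptyset$. The two sets can be taken as an initial and a final part of one long chain starting near $y$. A cheap chain for this condenser contains a chain $\Gamma_y\subset B(y,5t)$ of diameter at least $t$ and of $w$-sum at most $\varepsilon$.

Whenever $y,y'\in S$ and $d(y,y')\le3t$, join $\Gamma_y$ to $\Gamma_{y'}$ by a cheap chain, unless they already meet. Let $\Gamma$ be the union of all the $\Gamma_y$ and these joining chains. Then
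\[
\sum_{v\in\Gamma}w(v)\le CM^{1/8}\varepsilon.
\]

Divide $J$ into arcs of diameter at most $t$, and replace each division point by a nearest point of $S$. Following the corresponding chains, we get a closed path $J'$ tracing chains in $\Gamma$. By (L1), the cycle $J-J'$ is a sum of loops, each lying in a ball $B(y,2a)$ with $y\in J$. By (L2), $x$ and $q$ can be joined outside such a ball. So these loops are null-homologous in the annulus $X\setminus\{x,q\}$, while $J$ is not. Hence $J'$ meets every path from $x$ to $q$.

A path tracing a crossing chain can be prolonged to $x$ inside $B(x,3\lambda a)$, and to $q$ outside $B(x,98\lambda a)$. These prolongations miss $J'$, so the tracing path itself meets $J'$. By \eqref{block}, $1\le CM^{1/8}\varepsilon$. This is \eqref{small}.

\medskip\noindent
{\bf Step 3: Proving equicontinuity.}
Choose a condenser $(o,r,K_0,K_1)$ with $\delta\le r\le t$ and capacity at most $2m$. Let $\varphi:V\to[0,1]$ be its extremal function. By (L1), $K_0$ and $K_1$ are joined in $B(o,Cr)$ by a chain with at most $C(r/\delta)^Q$ vertices. Hence $m\ge c(\delta/r)^Q$, and $\delta/r\to0$ by \eqref{small}.

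For every vertex $v$, the component of $\{\varphi\ge\varphi(v)\}$ containing $v$ contains $K_1$. Otherwise it would miss both $K_0$ and $K_1$, and lowering $\varphi$ slightly on it would decrease the energy. Similarly, the component of $\{\varphi\le\varphi(v)\}$ containing $v$ contains $K_0$. These components thus have diameter at least $r$, and we may use them to form condensers of smaller scale. The definition of $m$ gives
\begin{equation}\label{osc}
m\,\osc(\varphi;V\cap B(z,10\rho))^2\le\mathcal E(\varphi;z,\rho)\qquad(z\in X,\ \delta\le\rho\le r).
\end{equation}

We now argue as in the Courant--Lebesgue lemma. Fix $R$ and small $\tau,\kappa>0$. Let $y,y'\in V\cap B(o,Rr)$ satisfy $d(y,y')\le\tau r$ and $\omega:=\varphi(y')-\varphi(y)>0$. For $\lambda\tau r<s\le r/(4\lambda)$, let $J_s$ be the curve of Lemma \ref{curve} around $y$.

The components of $\{\varphi\le\varphi(y)\}$ through $y$ and of $\{\varphi\ge\varphi(y')\}$ through $y'$ both leave $B(y,2\lambda s)$. So each comes within $4\lambda\delta$ of $J_s$. Cover the connected set $J_s$ by at most $C\kappa^{-Q}$ balls of radius $\kappa s$ centered on it. Far enough along our sequence we have $\kappa s\ge4\lambda\delta$. Then one of the centers $z$ satisfies
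\[
\osc(\varphi;V\cap B(z,10\kappa s))\ge c\kappa^Q\omega.
\]

Let $e(s)$ be the part of the sum $\mathcal E(\varphi;o,r)$ coming from the vertices with $s/2\le d(y,v)\le3s$. These include all vertices with $d(z,v)<s/2$, and on them $\theta_{o,r}\ge c(R)$. If $d(z,v)\ge s/2$, then
\[
\theta_{z,\kappa s}(v)\le\kappa^p\big(s/d(z,v)\big)^p\le C(R)\kappa^p\theta_{o,r}(v).
\]
Thus \eqref{osc} yields $m\kappa^{2Q}\omega^2\le C(R)(e(s)+\kappa^pm)$.

The sum of $e(s)$ over dyadic values of $s$ is at most $Cm$. So we can choose $s$ with $e(s)\le Cm/\log(1/\tau)$, and we obtain
\begin{equation}\label{modcont}
\omega^2\le C(R)\Big(\frac{\kappa^{-2Q}}{\log(1/\tau)}+\kappa^{14Q}\Big).
\end{equation}
The right side is as small as we wish if we choose first $\kappa$ and then $\tau$.

Extend $\varphi$ to a continuous function $u$ on $X$ by a partition of unity subordinate to the balls $B(v,\delta)$. Then $u=\varphi$ on $V$, which gives (a). By (L1) and the doubling property, any two vertices of $B(v,(H+1)\delta)$ are joined by a chain of length at most $C(H)$. Hence the sum in (c) is at most $C(R,H)m$, which tends to $0$. Finally, (b) follows from \eqref{modcont} and (c). This proves Proposition \ref{null}.

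\medskip\noindent
{\bf Step 4: Attaching sets to each point.}
Until the last paragraph of Step 7 we measure distances in $d/r_n$, and we often omit the index $n$. Thus $\delta\to0$ and $\diam X\to\infty$. Let $L\ge2$ and $\mathcal G$ be as in \S2.2.

For $j\ge1$, let $\mathcal B_j(x)$ be the set of $j$-bi-Lipschitz homeomorphisms $f$ of $X$ with $f(x)\in B(o,j)$. Put
\[
h_j(x,y)=\sup_{f\in\mathcal B_j(x)}|u(f(x))-u(f(y))|,
\]
with $\sup\emptyset=0$. This is continuous in $y$ and nondecreasing in $j$. For $i,j,T,R\ge1$, define
\begin{align*}
P(x;i)&=\{y\in B(x,i):h_i(x,y)>1/i\},\\
Z(x;j,R)&=\text{the component of $x$ in }\{y\in\overline B(x,R):h_j(x,y)\le1/j\},\\
F(x;T,j,R)&=B(x,T)\setminus Z(x;j,R).
\end{align*}
The set $Z(x;j,R)$ plays the role of the leaf through $x$. It decreases with $j$ and increases with $R$. If $T,j\ge i$, then $P(x;i)\subset F(x;T,j,R)$.

For $g\in\mathcal G$ we have $h_j(x,y)\le h_{Lj}(g(x),g(y))$. It follows that
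\begin{equation}\label{inv}
\begin{gathered}
g(P(x;i))\subset P(g(x);Li),\qquad g(Z(x;Lj,R/L))\subset Z(g(x);j,R),\\
g(F(x;T,j,R))\subset F(g(x);LT,Lj,R/L).
\end{gathered}
\end{equation}

Next fix $n$ and the parameters. Since $u$ is uniformly continuous, $h_j(x,x')\to0$ uniformly as $d(x,x')\to0$. If $d(x,x')<1$, then $\mathcal B_j(x)\subset\mathcal B_{Lj}(x')$, and so $h_j(x,y)\le h_j(x,x')+h_{Lj}(x',y)$. Together with (L1), this gives $\sigma>0$ such that $B(x,\sigma)\subset Z(x;j,R)$ for all $x$, and
\begin{equation}\label{near}
P(x;i)\subset P(x';Li),\qquad F(x;T,j,R)\subset F(x';LT,Lj,R/L)
\end{equation}
whenever $d(x,x')<\sigma$.

\medskip\noindent
{\bf Step 5: Showing that the leaves are long.}

\begin{lemma}\label{long}
Fix $j$ and $R$. For large $n$, the set $Z(o;j,R)$ contains a point at distance $R$ from $o$.
\end{lemma}
\begin{proof}
Call a sequence of continuous functions \emph{negligible} if it satisfies (c). By the doubling property, negligibility is preserved under composition with uniformly bi-Lipschitz homeomorphisms which move $o$ a bounded distance. It is also preserved under uniformly Lipschitz combinations of boundedly many sequences.

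Suppose that the lemma fails along a subsequence. Then $Z(o;j,R)$ has an open neighborhood $W$ with $\overline W\subset B(o,R)$ and $h_j(o,\cdot)>1/j$ on $\partial W$. By (b), there is $\tau\in(0,1)$, independent of $n$, such that the functions $u\circ f$ with $f\in\mathcal B_j(o)$ oscillate by at most $1/(4j)$ on each ball of radius $\tau$ centered in $\overline B(o,R)$.

Cover $\partial W$ by boundedly many such balls with centers on $\partial W$. We find boundedly many maps $f_l\in\mathcal B_j(o)$ for which
\[
\xi=\max_l|u\circ f_l-u(f_l(o))|
\]
is at least $3/(4j)$ on $\partial W$ and at most $1/(4j)$ on $B(o,\tau)$. Put $\chi=\min\{1,\max\{0,\frac32-2j\xi\}\}$ on $W$, and $\chi=0$ elsewhere.

The function $\chi$ is continuous. It is negligible, because by (L1) a point of $W$ and a nearby point outside $W$ are joined by a small path meeting $\partial W$. Also $B(o,\tau/\lambda)\subset Z(o;j,R)$, so $\chi=1$ on this ball.

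Transporting $\chi$ by $\mathcal G$, we obtain for each $y$ a function $\chi_y$ which equals $1$ on $B(y,\varepsilon)$ and $0$ outside $B(y,R')$. Here $\varepsilon=\tau/(\lambda L)$ and $R'=LR$. These functions are negligible when $d(o,y)$ is bounded.

Let $\rho=4\lambda R'$, and let $S$ be a maximal $\varepsilon$-separated subset of $B(o,\rho+2R')$. Its cardinality is bounded. The function
\[
\psi=\max\{\chi_y:y\in S\cap B(o,\rho+R')\}
\]
is negligible. It equals $1$ on $B(o,\rho)$ and $0$ outside $B(o,\rho+2R')$.

Take $q\notin B(o,3\rho)$. For $0<s<1$ the set $\{\psi=s\}$ separates $o$ from $q$. Since $X$ is a sphere, one of its components $C_s$ does so too. Let $z\in C_s$. By (L2), $C_s$ is not contained in $B(z,4R')$. Choose $y\in S$ with $d(y,z)<\varepsilon$. Then $\chi_y$ takes both values $0$ and $1$ on the continuum $C_s$. Hence
\[
\sum_{v:\,U_v\cap\{\psi=s\}\ne\emptyset}\ \sum_{y\in S}\osc(\chi_y;U_v)\ge1.
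\]
Integrating over $s$, we get
\[
1\le\sum_{y\in S}\sum_v\osc(\psi;U_v)\osc(\chi_y;U_v).
\]
By the Cauchy--Schwarz inequality the right side tends to $0$, a contradiction.
\end{proof}

By \eqref{inv} it follows that, for fixed $j$, $R\ge L$ and large $n$,
\begin{equation}\label{longall}
\diam Z(x;j,R)\ge R/L^2\qquad\text{for every }x\in X.
\end{equation}

\medskip\noindent
{\bf Step 6: Counting the sides of a leaf.}
For $i\ge10$ and $T,j\ge2i$, let $k_n(i,T,j,R)$ be the number of components of $F(o;T,j,R)$ meeting $P(o;i)$. It is positive by (a).

By (b), there is $\tau=\tau(i)\in(0,1)$ such that, for large $n$, we have $h_i(o,\cdot)>1/(2i)$ on the $\tau$-neighborhood of $P(o;i)$. This neighborhood then lies in $F(o;T,j,R)$. By (L1), points of $P(o;i)$ within $\tau/(2\lambda)$ of each other lie in one component. So $k_n$ is bounded in terms of $i$ alone.

Fix a nonprincipal ultrafilter on the indices, and let $k(i,T,j,R)$ be the limit of $k_n$ along it. This integer is nondecreasing in $i$ and $R$, and nonincreasing in $T$ and $j$. Hence
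\[
k_\infty(i)=\lim_{T\to\infty}\ \lim_{R\to\infty}\ \lim_{j\to\infty}k(i,T,j,R)
\]
exists and is nondecreasing in $i$.

\begin{lemma}\label{two}
We have $k_\infty(i)\le2$ for all $i$.
\end{lemma}
\begin{proof}
Let $(Y,o)$ be the ultralimit of the spaces $(X,d/r_n,o_n)$. It is proper, and any two of its points $y,y'$ lie in a continuum of diameter at most $\lambda d(y,y')$. In particular, $Y$ is connected, locally connected and separable. By (a) and (b), the functions $u_n$ have a continuous nonconstant limit $u_\infty$ on $Y$.

Let $Z_{j,R}$ be the ultralimit of the sets $Z(o_n;j,R)$. It is a continuum containing $o$, and so is $Z_R=\bigcap_jZ_{j,R}$. Let $Z$ be the closure of $\bigcup_RZ_R$. It is closed and connected.

We first show that $Y\setminus Z$ has at most two components. The argument is modeled on Moore's theorem on triods \cite{Moore}. For $y\in Y$, an ultralimit of maps in $\mathcal G$ gives a homeomorphism $g_y$ of $Y$ with $g_y(o)=y$. The approximating maps belong to $\mathcal B_j(o_n)$ for every large $j$. Therefore $u_\infty$ equals $u_\infty(y)$ on $g_y(Z)$. As $u_\infty$ takes uncountably many values, uncountably many of the sets $g_y(Z)$ are pairwise disjoint.

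Suppose that $Y\setminus Z$ has at least three components. Then each $g_y(Z)$ pairwise separates three points of a fixed countable dense set. Hence two disjoint sets $Z',Z''$ of this form pairwise separate the same three points. The connected set $Z''$ lies in one component of $Y\setminus Z'$. Two of the three points lie in other components, say $D_1$ and $D_2$. But $D_1\cup Z'\cup D_2$ is connected and misses $Z''$, so $Z''$ does not separate these two points. This is a contradiction.

Now let $P$ be the ultralimit of the sets $P(o_n;i)$. It is compact, and its distance from $Z$ is at least $\tau$. Choose a finite $\tau/(4\lambda)$-dense subset $\{p_l\}$ of $P$. Join any two of these points which lie in the same component of $Y\setminus Z$ by a continuum missing $Z$. Take $T\ge2i$ so that all these continua lie in $B(o,T-1)$.

Given $R$, the continua miss $Z_{j,R}$ for large $j$, by compactness. Approximate them by finite sequences of points of $X$ with small steps, and join consecutive points using (L1). For almost all $n$, this gives paths in $F(o_n;T,j,R)$ joining approximations $p_{l,n}\in P(o_n;i)$ of the points $p_l$. Every point of $P(o_n;i)$ is within $\tau/(2\lambda)$ of some $p_{l,n}$. Hence $k(i,T,j,R)\le2$, and the lemma follows.
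\end{proof}

\medskip\noindent
{\bf Step 7: Reaching a contradiction.}
Put $N=L^4$. By Lemma \ref{two}, there is $i$ with $k_\infty(i)=k_\infty(Ni)$. Choose successively large numbers $T\ge2Ni$, $R>6\lambda L^2NT$ and $j\ge2Ni$ such that
\[
k(i,NT,Nj,R)=k_\infty(i)=k_\infty(Ni)=k(Ni,T,j,NR).
\]
Fix an arbitrarily large $n$ for which $k_n$ agrees with $k$ at these two sets of parameters. For $0\le a\le4$, put
\[
P_a(x)=P(x;L^ai),\qquad F_a(x)=F(x;L^aT,L^aj,L^{4-a}R).
\]

We return to the original metric, and apply Lemma \ref{fixed} with $\rho=3NTr_n$, which tends to $0$. Condition (i) holds by \eqref{longall}, with the connected set $Z(x;Nj,R)$. Conditions (ii) and (iii) are \eqref{near} and \eqref{inv}. Condition (iv) is the equality above. Lemma \ref{fixed} says that such sets cannot exist, and the theorem is proved.
\qed

\section{Proof of Theorem \ref{T2}}
If $X$ is a quasisymmetric sphere, then (1) holds by invariance. We get (2) by pulling back the normalized area and the rotations of $\mathbb S^2$.

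Conversely, assume (1) and (2). Put $\eta_n(t)=n\max\{t^n,t^{1/n}\}$. Let $G_n$ be the set of homeomorphisms $f$ of $X$ such that $f$ and $f^{-1}$ are $\eta_n$-quasisymmetric and $f$ quasi-preserves $\mu$ with constant $n$. Every quasisymmetric map of a connected space is $\eta_n$-quasisymmetric for some $n$ (\cite{Heinonen}, Chapter 11). Each $G_n$ is compact, by the Arzel\`a--Ascoli theorem. So some $G_n$ is transitive by Lemma \ref{Baire}.

We show that $\mu$ is a doubling measure. Fix a ball $B(x,r)\ne X$. For each $y$, choose $f_y\in G_n$ with $f_y(x)=y$, and let $r_y$ be the distance from $y$ to $X\setminus f_y(B(x,r))$. With $H=\eta_n(2)+1$, we have
\[
B(y,r_y)\subset f_y(B(x,r)),\qquad f_y(B(x,2r))\subset B(y,Hr_y).
\]
By equicontinuity, $s=\inf_yr_y$ is positive. Every ball of radius $s$ has measure at most $n\mu(B(x,r))$.

Choose $y$ with $r_y\le2s$. The ball $B(y,Hr_y)$ is covered by $N$ balls of radius $s$, where $N$ depends only on $H$ and the doubling constants of $X$. Hence $\mu(B(x,2r))\le n^2N\mu(B(x,r))$.

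We now use a construction of David and Semmes (see \cite{Heinonen}, Chapter 14). Since $X$ is connected and $\mu$ is doubling, there are $\varepsilon>0$ and a metric $d'$, quasisymmetrically equivalent to $d$, such that $d'(x,y)$ is comparable to $\mu(B(x,d(x,y)))^\varepsilon$.

For $f\in G_n$, the set $f(B(x,d(x,y)))$ lies in the closed ball about $f(x)$ of radius $\eta_n(1)d(f(x),f(y))$. The same holds for $f^{-1}$. As $\mu$ is doubling and quasi-preserved, $f$ is bi-Lipschitz for $d'$. Theorem \ref{T1} applies to $(X,d')$, and so $(X,d)$ is a quasisymmetric sphere.
\qed

\section{Proof of Theorem \ref{T3}}
The set $\Sigma$ is doubling and bi-Lipschitz homogeneous. By Theorem \ref{T1}, it is enough to prove that it has bounded turning.

By Lemma \ref{Baire}, there is $L\ge2$ such that the family $\mathcal G$ of $L$-bi-Lipschitz homeomorphisms of $\mathbb R^3$ preserving $\Sigma$ is transitive on $\Sigma$. In this section $B(x,r)$ denotes a Euclidean ball.

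\begin{lemma}\label{sheets}
There are $r_0>0$ and an integer $N$ such that, for $x\in\Sigma$ and $r\le r_0$, at most $N$ components of $\Sigma\cap B(x,3Lr)$ meet $B(x,r)$.
\end{lemma}
\begin{proof}
The set $\mathbb R^3\setminus\Sigma$ has two components. Only one is bounded, so $\mathcal G$ preserves each of them. For some $r_0$ and all $r\le r_0$, each component contains a ball of radius $r$ whose boundary touches $\Sigma$.

Put $B=B(x,3Lr)$ and let $y\in\Sigma\cap B(x,r)$. Moving the two touching points to $y$ by $\mathcal G$, we find components $D_y,D'_y$ of $B\setminus\Sigma$ on different sides of $\Sigma$. Each has $y$ on its boundary and contains a ball of radius $r/L$. By volume, the number of possible pairs $(D_y,D_y')$ is bounded in terms of $L$.

Suppose that $y$ and $y'$ have the same pair $(D,D')$ but lie in different components of $\Sigma\cap B$. Let $\Sigma_0$ be the component of $y$, and let $\Sigma_1=(\Sigma\cap B)\setminus\Sigma_0$. Both sets are closed in $B$.

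The connected set $D\cup\{y\}\cup D'$ misses $\Sigma_1$, and $D\cup\{y'\}\cup D'$ misses $\Sigma_0$. Since $H_1(B)=0$, the Mayer--Vietoris sequence for $B\setminus\Sigma_0$ and $B\setminus\Sigma_1$ shows that $D$ and $D'$ lie in one component of $B\setminus\Sigma$. This is absurd, and the lemma follows.
\end{proof}

Let $d'(x,y)$ be the infimum of the Euclidean diameters of paths in $\Sigma$ joining $x$ to $y$. This metric induces the topology of $\Sigma$, and a path-connected set has the same diameter in both metrics. So $(\Sigma,d')$ has bounded turning, and the maps of $\mathcal G$ are $L$-bi-Lipschitz for $d'$. By Lemma \ref{LLC}, $(\Sigma,d')$ is linearly locally connected.

Suppose that $\Sigma$ does not have bounded turning in the Euclidean metric. Then there is a sequence of pairs $o,y$ with $r=|o-y|$ and $d'(o,y)=3Mr$, where $M\to\infty$. We have $r\to0$, and therefore also $Mr\to0$.

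Let $Z(x,R)$ be the component of $x$ in $\Sigma\cap B(x,R)$. For $0\le a\le a_*:=8N+3$, put
\[
E_a(x)=\big(\Sigma\cap B(x,2L^ar)\big)\setminus Z(x,L^{-a}Mr).
\]
For large $M$, the set $E_a(x)$ is a union of components of $\Sigma\cap B(x,2L^ar)$, and it increases with $a$. Also $y\in E_0(o)$. For $a<a_*$ we have $g(E_a(x))\subset E_{a+1}(g(x))$ for $g\in\mathcal G$, and $E_a(x)\subset E_{a+1}(x')$ when $d'(x,x')$ is small enough.

For $0\le l\le N$, let $k_l$ be the number of components of $E_{4N+3+4l}(o)$ meeting $E_{4N-4l}(o)$. These positive integers are nonincreasing in $l$. Since $L^3\ge3L$, Lemma \ref{sheets} gives $k_0\le N$. Hence $k_l=k_{l+1}$ for some $l<N$. For $0\le a\le4$, set
\[
P_a(x)=E_{4N-4l-4+a}(x),\qquad F_a(x)=E_{4N+3+4l+a}(x).
\]
These sets satisfy (ii)--(iv) of Lemma \ref{fixed} in $(\Sigma,d')$.

It remains to check (i). The components of $F_4(x)$ have diameter less than $\rho=5L^{a_*}r$. As $r\to0$ and the two metrics induce the same topology, the $d'$-distance from $x$ to the points of $F_4(x)$ tends to $0$ uniformly. The connected set $Z(x,L^{-a_*}Mr)$ misses $F_4(x)$ and contains the $d'$-ball about $x$ of radius $L^{-a_*}Mr$. Its diameter is at least $L^{-a_*}Mr$, which exceeds $2\lambda\rho$ for large $M$. So (i) holds as well, contradicting Lemma \ref{fixed}.
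\qed

\section{Proof of Corollary \ref{C1}}
A geodesic space has bounded turning. By Lemma \ref{Baire}, the sphere is homogeneous under $L$-bi-Lipschitz maps for a single $L$. Le Donne \cite{LD} proved that a geodesic surface which is locally homogeneous under uniformly bi-Lipschitz maps is locally doubling. By compactness our sphere is doubling, and Theorem \ref{T1} applies.
\qed

\section{Examples}
\begin{Ex}
Let $\ell$ be the arc-length metric on $\mathbb S^1$. The torus $(\mathbb S^1,\ell)\times(\mathbb S^1,\ell^{1/2})$ is doubling and linearly locally connected, and its isometries act transitively. No open subset of it embeds quasisymmetrically in the plane (cf.\ \cite{Tukia}). Thus the sphere cannot be replaced by the torus in Theorem \ref{T1}.
\end{Ex}

\begin{Ex}
The $3$-sphere with its standard Carnot--Carath\'eodory metric is geodesic, doubling and isometrically homogeneous. Its conformal dimension is $4$ \cite{Pansu}, so it is not quasisymmetric to the round $3$-sphere. Thus Theorem \ref{T1} and Corollary \ref{C1} do not extend to dimension three.
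\end{Ex}

\begin{Ex}
Let $\vartheta$ be the angular distance on $\mathbb S^2$. The function $t\mapsto1/\log(\pi e^2/t)$ is increasing and concave on $(0,\pi]$, so $d=1/\log(\pi e^2/\vartheta)$ is a metric. It is invariant under rotations and has bounded turning, but it is not doubling. Thus the doubling hypothesis cannot be removed from Theorem \ref{T1}.
\end{Ex}

\medskip\noindent
{\bf Homogeneity without a measure.}
A bi-Lipschitz map changes the scales $r_n$ and $\delta_n$ by a bounded factor. This is what allowed us to use one discretization at all points of $X$ in Step 4. In Theorem \ref{T2} the measure serves the same purpose. A general quasisymmetric map may change the scale by different amounts at different points, and our argument does not apply to it. We expect that the conclusion still holds.

\medskip
{\it Conjecture.} A doubling metric $2$-sphere of bounded turning whose quasisymmetric homeomorphisms act transitively is a quasisymmetric sphere.

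\end{document}
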